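\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ld}{{}^L}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Kal}{\mathrm{Kal}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\sgn}{sgn}
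\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cInd}{c-Ind}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title[Fargues--Scholze parameters of singular supercuspidals]{Fargues--Scholze parameters of singular supercuspidals: reduction to depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group over a $p$-adic field, with $p$ large. We prove that the Fargues--Scholze parameter of an arbitrary supercuspidal representation of $G$ is the transfer, along an explicit L-embedding, of the parameter of the depth $0$ part of its Yu datum. The equality holds on the whole Weil group when the smallest twisted Levi in the datum is unramified, and in general on a subgroup of bounded index containing inertia. For singular representations, only the restriction to inertia was previously known. We also show that stability and parabolic induction determine a semisimple Local Langlands Correspondence from its values on non-singular supercuspidals.
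\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the image of Frobenius under the Fargues--Scholze parameter \cite{FS} of a tame supercuspidal representation which is not assumed to be non-singular.

\subsection{Informal preview of results}
Let $F/\Q_p$ be a finite extension of ramification degree $e_F$, and let $G$ be a connected reductive $F$-group of absolute rank $n$. We assume throughout that
\begin{equation}\label{eq:hyp}
p>c(n)\,e_F,
\end{equation}
where $c(n)$ is a constant depending only on $n$ (see \S\ref{ss:hyp}). Coefficients are complex.

\subsubsection{Singular supercuspidals}
Under \eqref{eq:hyp}, every irreducible supercuspidal representation of $G(F)$ is of the form $\pi(\Psi)$, where $\Psi$ is a normalized Yu datum \cite{Yu01,Fin21,Kal19} and Yu's construction is twisted as in \cite{FKS23}. The datum provides a twisted Levi $G^0\subset G$, a depth $0$ supercuspidal representation $\pi_0$ of $G^0(F)$, and a character $\phi$ of $G^0(F)$.

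Cotner and Feng \cite{CF26a,CF26b} computed the restriction of $\rho^{\FS}(\pi(\Psi))$ to inertia. For \emph{non-singular} $\Psi$ they went further, and matched it with Kaletha's parameter \cite{Kal21b} on a subgroup of finite index. For singular $\Psi$ they showed that the parameter is reducible, but they did not determine any power of Frobenius, and they point out in \cite[\S7.2]{CF26a} that it is hard even to propose a candidate. The missing information is substantial. The Weil--Deligne parameter of a singular supercuspidal should have nonzero monodromy, and after semisimplification the monodromy can be seen only in the absolute values of the eigenvalues of Frobenius.

\subsubsection{Results}
The $\chi$-data of \cite{FKS23} define an L-embedding $\ld j_{G^0,G}\colon \ld G^0\to\ld G$. For any $\Psi$, put
\begin{equation}\label{eq:def}
\rho^{\Kal}(\Psi)=\ld j_{G^0,G}\circ\rho^{\FS}(\pi_0\otimes\phi).
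\end{equation}
This is Kaletha's parameter when $\Psi$ is non-singular (\S\ref{ss:embeddings}). Let $F_N/F$ be unramified of degree $N$.

\begin{thm}\label{thm:A}
Let $\Psi$ be any normalized irreducible Yu datum for $G$.
\begin{enumerate}
\item If $G^0$ is an unramified twisted Levi of $G$, then $\rho^{\FS}(\pi(\Psi))\sim\rho^{\Kal}(\Psi)$.
\item There is an integer $N$, depending only on $n$, such that in all cases
\[
\rho^{\FS}(\pi(\Psi))|_{W_{F_N}}\sim\rho^{\Kal}(\Psi)|_{W_{F_N}}.
\]
\end{enumerate}
\end{thm}

In particular, the absolute values of the Frobenius eigenvalues are always given exactly by \eqref{eq:def}. Since $\rho^{\FS}$ respects parabolic induction, the theorem reduces the Fargues--Scholze parameter of every irreducible representation of $G(F)$ to depth $0$, up to the finite ambiguity in (2).

\begin{example}
Suppose that $G^0$ is anisotropic modulo its center and is not a torus, and let $\pi_0$ be trivial. Then $\Psi$ is singular. By \cite[Theorem 1.0.3]{HKW22}, $\rho^{\FS}(\pi_0)$ is the semisimplification of the principal $\mathrm{SL}_2$ of $\wh{G^0}$. On $W_{F_N}$, therefore, $\rho^{\FS}(\pi(\Psi))$ is the semisimplification of a parameter whose monodromy is regular nilpotent in the Levi $\wh{G^0}\subset\wh G$.
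\end{example}

\begin{remark}
Theorem~\ref{thm:A} has three limitations. It requires characteristic $0$ and \eqref{eq:hyp}, which is more than \cite{CF26b} assumes. It takes the depth $0$ parameter $\rho^{\FS}(\pi_0)$ as an input, and does not compare it with Lusztig's classification. Finally, we do not prove that $N=1$ in general. Theorem~\ref{thm:B} shows that this last question has no further content for singular representations: it reduces to the non-singular case.
\end{remark}

\subsubsection{Methods}
The arguments of \cite{CF26b} are congruences modulo primes $\ell$, and a power of $q$ becomes a root of unity modulo $\ell$. We use harmonic analysis instead. By a theorem of Hansen \cite{Han26}, $\pi(\Psi)$ occurs in a stable character with positive coefficients on whose constituents $\rho^{\FS}$ is constant. We follow this character to depth $0$, to a quasi-split inner form, and then to a Levi subgroup, until a non-singular representation appears. There are three steps.
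\begin{enumerate}
\item Using the Weil representation of the $p$-adic symplectic space $\frg/\frg^0$, we define a reduction functor $R$ from representations of $G(F)$ to depth $0$ representations of $G^0(F)$. It commutes with Jacquet functors up to a character, and this character is exactly the discrepancy between the relevant L-embeddings.
\item We show that $R$ takes stable characters to characters which are stable on the elliptic set.
\item On a quasi-split group, a stable combination of depth $0$ supercuspidals with positive coefficients and a common parameter has a non-singular member. To see this, we compare the values of its degree polynomials at $q=1$ and at $q=0$.
\end{enumerate}

\subsection{A characterization of the semisimple correspondence}
On the group $G$, the argument uses only two properties of $\rho^{\FS}$. Call a family of semisimple parametrizations of the Levi subgroups of the inner forms of $G$ \emph{stable} if it is compatible with parabolic induction and its discrete packets support stable characters with positive coefficients which match across inner forms (Definition~\ref{def:stable}). Both properties are expected of any Local Langlands Correspondence, and $\rho^{\FS}$ has them.

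\begin{thm}[see Theorem~\ref{thm:main}]\label{thm:B}
Suppose that $G_{\der}$ is simply connected. Let $\rho$ be a stable parametrization which agrees with Kaletha's on non-singular supercuspidals. Then $\rho(\pi(\Psi))\sim\rho^{\Kal}(\Psi)$ for every $\Psi$. In particular, there is at most one such $\rho$.
\end{thm}

\subsection{Context and related work}

\subsubsection{Reduction to depth $0$}
Reduction to depth $0$ is known for Hecke algebras by Adler--Fintzen--Mishra--Ohara \cite{AFMO24}, and for categories of representations by Dat--Fintzen \cite{DF26}. The functor $R$ is a version of the Dat--Fintzen construction with one particular Heisenberg--Weil coefficient system. Fintzen--Kaletha \cite{FK26} have recast Yu's construction in terms of double covers and Weil indices. Proposition~\ref{prop:fks} is in the same spirit; we prove the form that we need. Mishra \cite{Mis26} constructs Langlands bijections which commute with reduction to depth $0$ by definition.

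\subsubsection{Parameters of singular representations}
Besides \cite{CF26b}, Fu \cite{Fu26} treats the inertial parameter in depth $0$. Takaya \cite{Tak26} obtains equalities of Fargues--Scholze parameters between certain supercuspidals of inner forms, including singular ones, from the geometry near unramified CM points.

\subsubsection{Stability}
The use of Waldspurger's theorem on Fourier transforms to prove stability goes back to \cite{KV06,DR09}, and it is applied to non-singular representations of positive depth in \cite{FKS23}. The descent in \S\ref{ss:transfer} is modelled on Kim--Murnaghan \cite{KM06}. The rational functions in \S\ref{sec:generic} are close to the elliptic fake degrees of Ciubotaru--Opdam \cite{CO15}.

\subsection{Outline of the paper}
In \S\ref{sec:notation} we fix notation and state the results on $\rho^{\FS}$ that we quote. In \S\ref{sec:weil} we express the twisted Yu construction through a $p$-adic Weil representation; the calculations are in Appendix~\ref{app}. The three steps above occupy \S\ref{sec:R}, \S\ref{sec:stability} and \S\ref{sec:generic}. The theorems are proved in \S\ref{sec:main}.

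\section{Notation and conventions}\label{sec:notation}

\subsection{Local fields}
Let $\cO_F$, $\frp$, $\varpi$ and $\F_q$ be the ring of integers, the maximal ideal, a uniformizer and the residue field of $F$. Fix a character $\psi$ of $F$ which is trivial on $\frp$ and induces a nontrivial character $\psi^0$ of $\F_q$, as in \cite[\S3]{CF26a}. We identify $\ol\Q_\ell$ with $\CC$ and take $\sqrt q>0$. The symbol $\sim$ denotes conjugacy under the dual group.

\subsection{Reductive groups}
Our conventions for buildings, Yu data, $\chi$-data and L-embeddings are those of \cite{CF26a}. In particular $[x]$ is the image of $x\in\cB(G)$ in the reduced building, $\Sigma=\Gal(\ol F/F)\times\{\pm1\}$, and $F_\alpha\supset F_{\pm\alpha}$ are the fields attached to a weight $\alpha$. Gothic letters denote $F$-points of Lie algebras. We write $\Omega$ for the absolute Weyl group, $A_G$ for the maximal split central torus, and $r_P$ for the normalized Jacquet functor. A virtual character is a finite complex linear combination of irreducible characters $\Theta_\pi$. It is \emph{positive} if its coefficients are real and nonnegative.

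\subsection{The hypothesis on $p$}\label{ss:hyp}
There are finitely many root data of rank $n$. Hence the degree of the splitting field of a maximal torus of $G$, and the minimal dimension of a faithful representation, are bounded in terms of $n$. We choose $c(n)$ so that the following standard facts hold for $G$, for a $z$-extension of bounded rank, and for their inner forms and reductive subgroups of full rank. One more lower bound on $q$ is imposed in Lemma~\ref{lem:uT}.
\begin{enumerate}[label=(\alph*)]
\item All tori are tame, $p\nmid|\Omega|$, and every positive depth in a Yu datum exceeds $10e_F/(p-1)$.
\item The exponential is an equivariant bijection from topologically nilpotent to topologically unipotent elements, and $\exp\frg_{x,r}=G(F)_{x,r}$ for $r>0$ \cite[Appendix B]{DR09}, \cite[Appendice B]{Wal08}.
\item Let $\frk\subset\frg$ be an $\cO_F$-lattice which is a Lie subalgebra of topologically nilpotent elements. Then $\exp\frk$ is a group, $\exp$ respects Haar measures and cosets of ideals, and
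\[
\log(\exp Y\exp Y')\equiv Y+Y'+\tfrac12[Y,Y']\pmod{[\frk,[\frk,\frk]]}.
\]
Indeed, by Engel's theorem, $e_F\dim G$ brackets with $\frk$ multiply any $\frk$-stable lattice into $p$ times itself. This absorbs the denominators in the Campbell--Hausdorff series.
\item There is an invariant symmetric bilinear form $B$ on $\frg$ such that the annihilator of $\frg_{x,r}$ under $\psi\circ B$ is $\frg_{x,(-r)+}$ \cite[\S4]{AR00}. We use the same form on inner twists.
\item Every $g\in G(F)_{[x]}$ is uniquely a commuting product $su$, where $u$ is topologically unipotent and a prime-to-$p$ power of $s$ lies in $X_*(A_G)(\varpi)$. This is the topological Jordan decomposition in $G(F)/X_*(A_G)(\varpi)$. It is compatible with conjugation over $\ol F$.
\end{enumerate}
If $B$ is nondegenerate on a subspace $V\subset\frg$, then $\gamma(V)$ denotes the Weil index of $v\mapsto\psi(\frac12B(v,v))$.

\subsection{The Fargues--Scholze correspondence}
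By \cite[Theorem I.9.6]{FS}, $\rho^{\FS}$ is compatible with normalized parabolic induction, twisting, central characters, and homomorphisms inducing isomorphisms of adjoint groups. Each regular function $z$ on the variety of semisimple parameters gives an element of the Bernstein center, acting on $\pi$ by $z(\rho^{\FS}(\pi))$. We also need the following.

\begin{thm}[{\cite[Theorem 1.1.1 and its corollary]{CF26b}}]\label{thm:CF}
Let $\pi$ be supercuspidal, with torus-character pair $(T,\theta)$, and let $\ld j_{T,G}$ be the L-embedding of \cite[Definition 4.5.1]{CF26a}.
\begin{enumerate}
\item The restrictions of $\rho^{\FS}(\pi)$ and $\ld j_{T,G}\circ\ld\theta$ to inertia are conjugate.
\item If $\pi$ is non-singular, the same holds on $W_{F_N}$ for an explicit $N$, and $N=1$ if $T$ is maximally unramified in $G$.
\item $\pi$ is non-singular if and only if $\rho^{\FS}(\pi)$ is irreducible.
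\end{enumerate}
Moreover, $\rho^{\FS}$ has finite fibers and preserves depth.
\end{thm}

By \cite[Theorem 10.2.1]{CF26a}, it suffices in (2) that restriction to $W_{F_N}$ kill the first cohomology of $W_F/I_F$ with values in a finite module of order bounded in terms of $n$. So one $N$ works for all groups of rank $n$.

\section{Yu's construction and the Weil representation}\label{sec:weil}

From here through \S\ref{ss:mainthm}, $G_{\der}$ is simply connected. The same is then true for twisted Levis, and centralizers of semisimple elements are connected.

\subsection{Towers}\label{ss:towers}
By a \emph{tower} we mean the part $((G^i),(r_i),(\phi_i))_{0\le i\le d}$ of a normalized Yu datum \cite[\S6.1]{CF26a}. Thus $G^0\subset\dots\subset G^d=G$ are twisted Levis, possibly with repetitions, and $Z(G^0)/Z(G)$ is anisotropic. Put $\phi=\prod_i\phi_i|_{G^0(F)}$.

Each $\phi_i$ factors through $(G^i/G^i_{\der})(F)$. So there is $X_i$ in the center of $\frg^i$ with $\phi_i(\exp Y)=\psi(B(X_i,Y))$ for all topologically nilpotent $Y\in\frg^i$. For $i<d$ it is $G^{i+1}$-generic of depth $-r_i$. Put
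\[
X=\sum_iX_i,\qquad \psi_X(\exp Y)=\psi(B(X,Y)).
\]
Let $\frn^i$ be the orthogonal complement of $\frg^i$ in $\frg^{i+1}$, and let $\frn=\bigoplus_{i<d}\frn^i$. This space has the $G^0$-invariant symplectic form $\langle v,v'\rangle=\sum_iB(X_i,[v_i,v_i'])$. For $x\in\cB(G^0)$, the lattices
\[
L_x=\bigoplus_i\frn^i_{x,r_i/2},\qquad L_x^+=\bigoplus_i\frn^i_{x,r_i/2+}
\]
are dual to each other under $\psi(\langle\cdot,\cdot\rangle)$.

A cocycle $z$ with values in $G^0/Z(G)$ twists a tower for $G$ to a tower $(G^i_z)$ for the inner form $G_z$. The centers and abelianizations do not change, so neither do the $X_i$ and $\phi_i$. The group $Z(G^0)/Z(G)$ is an anisotropic torus, so its $\mathrm H^2$ vanishes. Hence $z$ can be chosen with $G^0_z$ quasi-split.

\subsection{The Weil representation of $G^0(F)$}\label{ss:weil}
For a symplectic space $V$, let $(h,S)$ be the smooth Heisenberg representation, with $h(v)h(v')=\psi(\frac12\langle v,v'\rangle)h(v+v')$.

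Let $E/E_0$ be a quadratic extension of finite extensions of $F$, with character $\kappa$ of $E_0^\times$. Suppose that $\langle\cdot,\cdot\rangle$ is $\Tr_{E/F}$ of a skew-Hermitian form on $V$. For each character $\chi$ of $E^\times$ extending $\kappa$, Kudla's splitting \cite{Kud94}, \cite[\S1 and Appendix]{HKS96} gives a representation $\omega_{V,\chi}$ of $\mathrm U(V)$ on $S$. It satisfies $\omega_{V,\chi}(g)h(v)=h(gv)\omega_{V,\chi}(g)$ and the following.
\begin{enumerate}[label=(K\arabic*)]
\item $\omega_{V_1\oplus V_2,\chi}$ restricts to $\omega_{V_1,\chi}\boxtimes\omega_{V_2,\chi}$.
\item If $D\subset V$ is a Lagrangian $E$-subspace, its stabilizer acts on the line of $D$-coinvariants of $S$ by $\chi(\det_D)|\det_D|_E^{1/2}$.
\end{enumerate}
These properties characterize the family $(\omega_{V,\chi})_V$. Indeed, two candidates for $V\oplus(-V)$ differ by a character, which factors through the determinant and is trivial by (K2), and (K1) then recovers $\omega_{V,\chi}$. Two consequences follow.
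\begin{enumerate}[label=(K\arabic*),start=3]
\item If $\zeta(a)=\zeta^1(a/\ol a)$, then $\omega_{V,\chi\zeta}=\omega_{V,\chi}\otimes(\zeta^1\circ\det)$.
\item If the form on $V$ is the trace of a skew-Hermitian form over a field $E'=E\otimes_{E_0}E_0'$, then $\omega_{V,\chi}$ restricts to $\omega_{V,\chi\circ\Nm_{E'/E}}$ on the smaller unitary group.
\end{enumerate}

We return to the tower. For each weight $\beta$ of the central torus of $G^i$ on $\frn^i$, let $\chi''_\beta$ be the character of $F_\beta^\times$ from \cite[\S4.2]{CF26a}. It is tame, has order dividing $4$, and is trivial when $\beta$ is asymmetric. The $\Sigma$-orbits of these weights give a $G^0$-stable orthogonal decomposition $\frn=\bigoplus\frn_\beta$, compatible with $L_x$ and $L_x^+$.
\begin{itemize}
\item If $\beta$ is symmetric, then $\frn_\beta$ is skew-Hermitian over $F_\beta/F_{\pm\beta}$. Let $\omega_\beta=\omega_{\frn_\beta,\chi''_\beta}$.
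\item If $\beta$ is asymmetric, then $\frn_\beta=D\oplus D^*$ with $G^0$-stable Lagrangians. Let $\omega_\beta$ be the unitarily normalized action on $C_c^\infty(D^*)$ by change of variables.
\end{itemize}
Let $\omega=\bigotimes\omega_\beta$. It is a representation of $G^0(F)$ on the Heisenberg representation $S$ of $\frn$.

Let $T\subset G^0$ be a maximal torus. For a root $\alpha$ of $T$ on $\frn$ lying over $\beta$, put $\chi''_\alpha=\chi''_\beta\circ\Nm_{F_\alpha/F_\beta}$. Decompose $\frn=\bigoplus\frn_\alpha$ according to $\Sigma$-orbits of roots. By (K1), (K2) and (K4),
\begin{equation}\label{eq:rootwise}
\omega|_{T(F)}=\bigotimes_\alpha\omega_\alpha\circ\alpha.
\end{equation}
Here $\omega_\alpha=\omega_{\frn_\alpha,\chi''_\alpha}$ if $\alpha$ is symmetric. If $\alpha$ is asymmetric, $\omega_\alpha$ is $\chi''_\alpha$ times the normalized action of $F_\alpha^\times$ by change of variables.

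\begin{lemma}\label{lem:trace}
Let $g=su\in G^0(F)_{[x]}$, and write $\frn=\frn^s\oplus\frn'$ with $\frn'=(s-1)\frn$. There is a self-dual lattice $\Lambda\subset\frn^s$, stable under $\log u$ and lying between $L_x^+\cap\frn^s$ and $L_x$, such that the trace of $\omega(g)$ on the vectors fixed by $\Lambda\oplus(L_x^+\cap\frn')$ is
\[
\gamma(\frn')\Delta(s).
\]
Here $\Delta(s)\in\CC^\times$ depends only on the $G^0(\ol F)$-conjugacy class of $s$, also across the twists $G^0_z$, and $\Delta(1)=1$.
\end{lemma}

\begin{proof}
See \S\ref{app:trace}.
\end{proof}

\subsection{Comparison with the twisted Yu construction}
Let $S_x$ be the space of $L_x^+$-fixed vectors in $S$. It is the Heisenberg representation of $L_x/L_x^+$, so it carries the finite Weil representation $\omega_x^{\mathrm{fin}}$ of $G^0(F)_{[x]}$ \cite{Ger77}. Let $\epsilon$ be the sign character of \cite{FKS23}, as in \cite[\S3.3]{CF26a}.

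\begin{prop}\label{prop:fks}
The group $G^0(F)_{[x]}$ acts on $S_x\subset\omega$ by $\epsilon\otimes\omega_x^{\mathrm{fin}}$.
\end{prop}

\begin{proof}
See \S\ref{app:fks}.
\end{proof}

Put $\frk_x=\frg^0_{x,0+}\oplus L_x$ and $\frk_x^+=\frg^0_{x,0+}\oplus L_x^+$, and let $K_x^1$ and $K_x^+$ be their exponentials. We have $[\frk_x,\frk_x]\subset\frk_x^+$. If $Y,Y'\in\frk_x$ have components $v,v'\in L_x$, then
\begin{equation}\label{eq:form}
B(X,[Y,Y'])\equiv\langle v,v'\rangle\pmod\frp.
\end{equation}
This holds because $\ad X$ kills $\frg^0$ and acts on $\frn^i$ as $\ad X_i$ plus terms of larger depth. By \S\ref{ss:hyp}(c), $\psi_X$ is a character of $K_x^+$, and $\exp Y\mapsto\psi_X(\exp Y)h(v)$ is a representation of $K_x^1$ on $S_x$. It is the only irreducible representation of $K_x^1$ lying over $\psi_X$. Letting $G^0(F)_{[x]}$ act by $\phi\otimes\omega$ extends it to a representation $\kappa_x$ of $K_x=G^0(F)_{[x]}K_x^1$.

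\begin{lemma}\label{lem:yu}
If $\Psi$ consists of the tower together with $(x,\tau)$, then $\pi(\Psi)\cong\cInd_{K_x}^{G(F)}(\kappa_x\otimes\tau)$.
\end{lemma}

\begin{proof}
By \cite[\S6]{CF26a}, $\pi(\Psi)$ is induced from a representation $\kappa'\otimes\tau$ of $K_x$. Here $\kappa'$ has dimension $\dim S_x$, is $\psi_X$-isotypic on $K_x^+$, and restricts to $\phi\otimes\epsilon\otimes\omega_x^{\mathrm{fin}}$ on $G^0(F)_{[x]}$. Hence $\kappa'$ and $\kappa_x$ differ by a character of $K_x/K_x^1$. They have the same trace on $G^0(F)_{[x]}$ by Proposition~\ref{prop:fks}. The trace of a finite Weil representation never vanishes, so the character is trivial.
\end{proof}

\section{Reduction to depth $0$}\label{sec:R}

\subsection{The reduction functor}
Let $\pi$ be a smooth representation of $G(F)$. Let $\be_x$ be the idempotent attached to $(K_x^+,\psi_X)$, and put
\[
V_x(\pi)=\Hom_{K_x^1}(\kappa_x,\pi),\qquad\text{so that}\qquad \be_x\pi=S_x\otimes V_x(\pi).
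\]
An element $g\in G^0(F)$ maps $V_x(\pi)$ to $V_{gx}(\pi)$ through $\pi$ and $\phi\otimes\omega$.

\begin{prop}\label{prop:R}
There is an exact functor $R=R_G$ from smooth representations of $G(F)$ to depth $0$ representations of $G^0(F)$, with natural $G^0(F)$-equivariant identifications
\[
(R\pi)^{G^0(F)_{x,0+}}=V_x(\pi)\qquad(x\in\cB(G^0)).
\]
It preserves finite length. For $y$ sufficiently close to $x$, the idempotent $\be_y$ acts on $S_x\otimes V_x(\pi)$ as the tensor product of the projections onto $S_y$ and $V_y(\pi)$.
\end{prop}

\begin{proof}
For $y$ close to $x$ we have $L_x^+\subset L_y^+\subset L_y\subset L_x$ and $G^0(F)_{x,0+}\subset G^0(F)_{y,0+}\subset G^0(F)_{x,0}$. The group $K_y^+$ is the product of $G^0(F)_{y,0+}$ and the normal subgroup $\exp(\frg^0_{x,0+}\oplus L_y^+)$. The latter cuts out $S_y\otimes V_x(\pi)$, and the former acts on $S_y$ by $\psi_X$. Thus
\[
\be_y\pi=S_y\otimes V_x(\pi)^{G^0(F)_{y,0+}}.
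\]
So restriction of homomorphisms from $S_x$ to $S_y$ identifies $V_x(\pi)^{G^0(F)_{y,0+}}$ with $V_y(\pi)$.

The resulting injections $V_y(\pi)\to V_x(\pi)$ are transitive and equivariant. They are bijective when $x$ and $y$ lie in the same facet. Facets are convex, so we obtain an equivariant coefficient system on the reduced building of $G^0$. Its value at a facet is the space of invariants, under the pro-$p$ radical of that facet, in its value at any vertex of the facet. By the theorem of Wang and Lanard \cite{Lan21}, $\mathrm H_0$ is an equivalence from such systems to depth $0$ representations, inverse to taking invariants. Let $R\pi$ be this $\mathrm H_0$. Its length is at most the sum of the $\dim V_x(\pi)$ over the vertices of a chamber.
\end{proof}

\subsection{Jacquet functors}\label{ss:jacquet}
Let $P^0=M^0U^0$ be a parabolic subgroup of $G^0$, and put $M=Z_G(A_{M^0})$. Choose a parabolic $P=MU$ of $G$ with $P\cap G^0=P^0$. The groups $M^i=M\cap G^i$ and the restrictions of the $\phi_i$ form a tower for $M$ (cf.\ \cite[Lemma 9.3.1]{CF26a}). We mark the objects attached to it with $M$. Its $\chi$-data $\chi''_M$ need not be the restriction of $\chi''$.

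Put $\frn_U=\frn\cap\Lie U$. The $\frn_U$-coinvariants of $S$ form the Heisenberg representation of $\frn_M$. So $M^0(F)$ acts on them by
\begin{equation}\label{eq:eta}
\omega_M\otimes\eta\,|{\det}_{\frn_U}|^{1/2}
\end{equation}
for some character $\eta$ of $M^0(F)$.

To compute $\eta$, let $T\subset M^0$ be a maximal torus. For a root $\alpha$ of $T$ on $\frn$, put $\zeta_\alpha=\chi''_\alpha/\chi''_{M,\alpha}$ if $\alpha$ is a root of $M$, and $\zeta_\alpha=\chi''_\alpha$ otherwise. In the second case $\alpha$ is asymmetric. Let $\zeta_\alpha^1=\zeta_\alpha$ for asymmetric $\alpha$, and define $\zeta_\alpha^1$ as in (K3) for symmetric $\alpha$. Then \eqref{eq:rootwise} and (K3) give
\begin{equation}\label{eq:etaT}
\eta|_{T(F)}=\prod_{\alpha\bmod\Sigma}\zeta_\alpha^1\circ\alpha.
\end{equation}
In particular $\eta$ has depth $0$ and is constant on strongly regular stable classes.

\begin{prop}\label{prop:jacquet}
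For $x\in\cB(M^0)$ there is an isomorphism of representations of $M^0(F)_{[x]_M}$
\[
V_x^M(r_P\pi)\cong(\eta\otimes r_{P^0}R\pi)^{M^0(F)_{x,0+}}.
\]
\end{prop}

\begin{proof}
Order the set $I=x+X_*(A_{M^0})\otimes\RR$ by declaring $y\le y'$ if all roots in $U$ are nonnegative on $y'-y$. This set is directed, and $M^0(F)_{[x]_M}$ acts on it by translations.

For $y\in I$, the group $K_y^+$ has an Iwahori decomposition with Levi part $K_{M,x}^+$, and $\psi_X$ is trivial on both unipotent parts. As $y$ increases, the part in $U$ exhausts $U(F)$ and the opposite part shrinks to $1$. So for $y\le y'$ the map $\be_{y'}\colon\be_y\pi\to\be_{y'}\pi$ is the average over $U(F)\cap K_{y'}^+$. These maps are transitive, and
\[
\varinjlim_{y\in I}\be_y\pi=\be^M_x(\pi_U).
\]
The same reasoning applies to $S$ and to $R\pi$. It identifies $\varinjlim S_y$ with the $L_{M,x}^+$-fixed vectors in $S_{\frn_U}$, and $\varinjlim V_y(\pi)$ with the $M^0(F)_{x,0+}$-fixed vectors in $(R\pi)_{U^0}$.

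Subdivide a segment $[y,y']$ so finely that the last assertion of Proposition~\ref{prop:R} applies, in one order or the other, to consecutive points. This shows that the identifications $\be_y\pi=S_y\otimes V_y(\pi)$ respect the transition maps. Now pass to the limit, and use \eqref{eq:eta} and the equality $\delta_P=\delta_{P^0}|{\det}_{\frn_U}|$ of modulus characters on $M^0(F)$.
\end{proof}

\section{Stability}\label{sec:stability}

\subsection{Stable families}\label{ss:families}
Let $(H_j)$ be a finite family of inner twists of a reductive group, with repetitions allowed. A family $(f_j)$ of compactly supported locally constant measures on the $H_j(F)$ is \emph{unstable} if the sum of their pushforwards to the common adjoint quotient is zero. Equivalently, their stable orbital integrals sum to zero. The same definition applies to Lie algebras.

A family $(\Theta_j)$ of virtual characters is \emph{stable} if $\Theta_j(g)=\Theta_k(g')$ whenever $g$ and $g'$ are strongly regular and conjugate over $\ol F$. It is \emph{stable on the elliptic set} if this holds for elliptic $g,g'$. A measure is \emph{cuspidal} if its non-elliptic regular orbital integrals vanish, or equivalently if its trace on every properly induced representation vanishes \cite{Kaz86}. We quote four facts.
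\begin{enumerate}[label=(S\arabic*)]
\item If $(f_j)$ is unstable and $z$ is a regular function on the variety of semisimple parameters, then $(z*f_j)$ is unstable. This is Hansen's theorem \cite{Han26} for extended pure inner forms. For other inner forms, embed $H_j$ in a group $\wt H_j$ with connected center, the same derived group, and $\wt H_j(F)=Z(\wt H_j)(F)H_j(F)$ \cite[\S5.1]{Kal18}.
\item A family of combinations of essentially square-integrable characters which is stable on the elliptic set is stable \cite[Theorems 6.1 and 6.2]{Art96}.
\item If $\Theta$ is stable, then so is $r_P\Theta$. This follows from Casselman's formula for the character of a Jacquet module and the linear independence of characters of $A_M(F)$.
\item For a measure $\mu$ on $\frh$, let $\cF\mu$ be the function $\wh\mu(Z)=\int\psi(B(Y,Z))\,d\mu(Y)$ times the self-dual Haar measure. Then $(\mu_j)$ is unstable if and only if $(\gamma(\frh_j)\cF\mu_j)$ is unstable. Here $\gamma(\frh_j)^2$ is independent of $j$. This is Waldspurger's theorem \cite{Wal97,KP}; see also \cite[Theorem 4.1.3]{KV12}.
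\end{enumerate}

Write $\Theta[\lambda]$ for the part of $\Theta$ whose constituents have Fargues--Scholze parameter $\lambda$.

\begin{lemma}\label{lem:parts}
If $(\Theta_j)$ is stable on the elliptic set, then so is $(\Theta_j[\lambda])$.
\end{lemma}

\begin{proof}
Stability on the elliptic set is equivalent to vanishing on all unstable cuspidal families. These are preserved by the functions $z$ of (S1). Choose $z$ equal to $1$ at $\lambda$ and to $0$ at the other parameters occurring in the $\Theta_j$.
\end{proof}

Call the Haar probability measure on a coset $gH(F)_{x,0+}$, with $g\in H(F)_{[x]}$, a \emph{basic measure}.

\begin{lemma}\label{lem:basic}
Let the $\Theta_j$ be virtual characters of depth $0$.
\begin{enumerate}
\item If $\Theta_j$ kills all basic measures, it vanishes on the elliptic set.
\item If $\sum_j\Theta_j(f_j)=0$ for each unstable family of linear combinations of basic measures, then $(\Theta_j)$ is stable on the elliptic set.
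\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_0$ be the characteristic function of the tame parameters. It gives the depth $0$ projector, by Theorem~\ref{thm:CF}. We have $\Theta_j(f)=\Theta_j(z_0*f)$, and $z_0$ preserves instability. So it is enough to show that for cuspidal $f$ on $H(F)$, the measure $z_0*f$ has the same orbital integrals as a combination of basic measures.

Suppose first that $A_H=1$. The trace of $z_0*f$ vanishes on properly induced representations and in positive depth. It is therefore the elliptic pairing with a virtual representation of depth $0$ \cite{Kaz86}. This pairing is the trace of an Euler--Poincar\'e function \cite[\S III.4]{SS97}, \cite{MS10}, which in depth $0$ is a combination of basic measures. Measures with the same traces have the same orbital integrals \cite{Kaz86}.

In general we may assume that $f$ is supported on one coset of the common kernel of the unramified characters. We then argue in $H(F)/X_*(A_H)(\varpi)$, into which that coset injects.
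\end{proof}

\subsection{Descent of stability}\label{ss:transfer}
Fix a tower, and let $z$ run through finitely many cocycles as in \S\ref{ss:towers}.

\begin{prop}\label{prop:transfer}
Let $(\Theta_z)$ be a stable family of virtual characters of the $G_z(F)$. Then the family $(\gamma(\frn_z)R\Theta_z)$ on the $G^0_z(F)$ is stable on the elliptic set.
\end{prop}

We first study one basic measure, and omit $z$ from the notation. Let $\delta$ be the basic measure on $gG^0(F)_{x,0+}$, and write $g=su$. Let $H$ and $H^0$ be the centralizers of $s$ in $G$ and $G^0$, so that $\frh=\frh^0\oplus\frn^s$. Put $\frh^0_{x,r}=\frh^0\cap\frg^0_{x,r}$. With $\Lambda$ as in Lemma~\ref{lem:trace}, let $\frk=\frh^0_{x,0+}\oplus\Lambda$. Define
\begin{align*}
\mu^0&=\text{the Haar probability measure on }\log u+\frh^0_{x,0+},\\
\mu&=\psi(-B(X,\cdot))\text{ times the Haar probability measure on }\log u+\frk.
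\end{align*}
By \eqref{eq:form}, $\psi(B(X,\cdot))$ kills all brackets in the Lie lattice $\cO_F\log u+\frk$. Hence $\mu$ is invariant under $\Ad(\exp\frk)$.

We will use the following descent principle. Let $K$ be an open pro-$p$ subgroup normalized by $s$ and $u$. Then conjugation gives a bijection
\begin{equation}\label{eq:descent}
K\times^{K^s}(gK^s)\longrightarrow gK
\end{equation}
which respects probability measures. This follows from the Schur--Zassenhaus theorem in finite quotients, since $s$ acts with order prime to $p$. In particular, class functions have the same integral against $\delta$ as against $s\cdot\exp_*\mu^0$.

\begin{lemma}\label{lem:test}
For every virtual character $\Theta$ of $G(F)$,
\[
\int\Theta(s\exp Y)\,d\mu(Y)=\phi(s)\Delta(s)\gamma(\frn')\cdot(R\Theta)(\delta).
\]
\end{lemma}

\begin{proof}
We may take $\Theta=\Theta_\pi$. Put $\wt\Lambda=\Lambda\oplus(L_x^+\cap\frn')$ and $K=\exp(\frg^0_{x,0+}\oplus\wt\Lambda)$. Then $\psi_X$ is a $g$-invariant character of $K$, and its eigenspace in $\pi$ is $S^{\wt\Lambda}\otimes V_x(\pi)$. By Lemma~\ref{lem:trace}, the trace of $g$ on this space is $\phi(g)\gamma(\frn')\Delta(s)(R\Theta)(\delta)$. By \eqref{eq:descent} and \S\ref{ss:hyp}(c), the same trace equals
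\[
\int_K\Theta(gk)\psi_X(k)^{-1}dk=\int_{\exp\frk}\Theta(suk)\psi_X(k)^{-1}dk=\phi(u)\int\Theta(s\exp Y)\,d\mu(Y).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fourier}
The pushforward of $\cF\mu$ to the adjoint quotient of $\frh$ equals $|\det(\ad X|\frn^s)|^{1/2}$ times the pushforward of $\cF\mu^0$ along $Z\mapsto X+Z$.
\end{lemma}

\begin{proof}
The annihilator of $\frk$ in $\frh$ is $\frk^\perp=\frh^0_{x,0}\oplus\Lambda^\perp$, and $\Lambda^\perp=[\Lambda,X]$ by \eqref{eq:form}. So $\Lambda^\perp$ has self-dual volume $|\det(\ad X|\frn^s)|^{1/2}$.

The function $\wh{\mu^0}$ is supported on $\frh^0_{x,0}$. The function $\wh\mu$ is supported on $X+\frk^\perp$, is invariant under $\Ad(\exp\frk)$, and satisfies $\wh\mu(X+Z)=\wh{\mu^0}(Z)$ for $Z\in\frh^0_{x,0}$. It is therefore enough to show that
\[
\Phi\colon\frh^0_{x,0}\oplus\Lambda\to\frk^\perp,\qquad\Phi(Z,v)=\Ad(\exp v)(X+Z)-X,
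\]
is a bijection which respects Haar probability measures.

Let $d_x$ denote depth at $x$. For $Y=Y^0+\sum v_i\in\frg^0\oplus\frn$, define
\[
\nu(Y)=\min_i\{d_x(Y^0),\,d_x(v_i)-r_i/2\},\qquad \nu^*(Y)=\min_i\{d_x(Y^0),\,d_x(v_i)+r_i/2\}.
\]
For $v\in\frn$, genericity gives $\nu^*([v,X])=\nu(v)$. Since $[\frg^i,\frn^i]\subset\frn^i$ and $[\frn^i,\frn^i]\subset\frg^{i+1}$, we also have
\[
\nu^*([v,Y])\ge\nu(v)+\nu^*(Y).
\]
For the $\frn$-component of $[v,Y]$ this bound improves by $r_0/2$. The $\frg^0$-component vanishes if $Y\in\frg^0$. So any two successive brackets with elements of $\frn$ gain at least $r_0/2$.

Write $\Phi=\Phi_0+\Phi_1$, where
\[
\Phi_0(Z,v)=Z+\tfrac12[v,[v,X]]^0+[v,X].
\]
The map $\Phi_0$ is triangular, and it is a bijective isometry from $(\frh^0_{x,0}\oplus\Lambda,\nu)$ to $(\frk^\perp,\nu^*)$. Every term of $\Phi_1$ gains a fixed positive amount; the factorials are controlled by \S\ref{ss:hyp}(a). So $\Phi_1$ is a strict contraction with values in $\{Y\in\frh:\nu^*(Y)>0\}\subset\frk^\perp$. By the contraction mapping theorem $\Phi$ is a bijective isometry. It matches balls of each radius, so it respects the measures.
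\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
Let $(c_j\delta_j)$ be an unstable family, with $c_j\in\CC$ and $\delta_j$ a basic measure on $G^0_{z_j}(F)$. By Lemma~\ref{lem:basic}, we must show that
\begin{equation}\label{eq:goal}
\sum_jc_j\gamma(\frn_{z_j})(R\Theta_{z_j})(\delta_j)=0.
\end{equation}
Attach $s_j,\frh_j,\frh_j^0,\mu_j,\mu_j^0$ to $\delta_j$ as above. Different geometric classes of $s_j$ contribute to disjoint parts of the adjoint quotient. So we may assume that all the $s_j$ are $G^0(\ol F)$-conjugate. The conjugating elements make the pairs $H_j^0\subset H_j$ inner twists of each other, compatibly with $X$.

By \eqref{eq:descent}, the family $(c_j\mu_j^0)$ is unstable. By (S4), so is $(c_j\gamma(\frh_j^0)\cF\mu_j^0)$. By Lemma~\ref{lem:fourier}, so is $(c_j\gamma(\frh_j^0)\cF\mu_j)$. Now $\gamma(\frh_j)=\gamma(\frh_j^0)\gamma(\frn^{s_j})$, and the squares of these three numbers do not depend on $j$. A second use of (S4) therefore shows that $(c_j\gamma(\frn^{s_j})\mu_j)$ is unstable. As $(\Theta_z)$ is stable,
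\[
\sum_jc_j\gamma(\frn^{s_j})\int\Theta_{z_j}(s_j\exp Y)\,d\mu_j(Y)=0.
\]
The factor $\phi(s_j)\Delta(s_j)$ is independent of $j$, and $\gamma(\frn^{s_j})\gamma(\frn_j')=\gamma(\frn_{z_j})$. So Lemma~\ref{lem:test} turns this into \eqref{eq:goal}.
\end{proof}

\section{Non-singular members of stable characters}\label{sec:generic}

\subsection{Statement and reductions}

\begin{prop}\label{prop:generic}
Let $H$ be quasi-split, with $H_{\der}$ simply connected. Let $\Theta\neq0$ be a positive combination of depth $0$ supercuspidal characters of $H(F)$ with a common Fargues--Scholze parameter. If $\Theta$ is stable on the elliptic set, then it has a non-singular constituent.
\end{prop}

The hypotheses pass to the restriction of $\Theta$ to $H_{\der}(F)$. By Theorem~\ref{thm:CF}(3), the conclusion can be checked there as well. So assume that $H$ is semisimple and simply connected.

For a vertex $x$, let $\ol H_x$ be the reductive quotient, and let $\Theta_x$ be the character of $\ol H_x(\F_q)$ obtained from $\Theta$ by taking $H(F)_{x,0+}$-invariants. It is a positive combination of cuspidal characters, and it is nonzero for some $x$.

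We recall some facts about the elliptic maximally unramified maximal tori $T\subset H$; see \cite[\S3.4]{Kal19}.
\begin{itemize}
\item Their $H(F)$-conjugacy classes correspond to the classes of pairs $(x,\ol T)$, where $x$ is a vertex and $\ol T\subset\ol H_x$ is an anisotropic maximal torus. The group $W_T=N_H(T)(F)/T(F)$ is the rational Weyl group of $\ol T$.
\item An $F$-pinning of $H$ determines a vertex $x_0$. The roots of $\ol H_{x_0}$ are the non-divisible relative roots of $H$ over $F^{\mathrm{unr}}$, and its Weyl group is $\Omega^{I_F}$.
\item Stable classes of tori $T$, and classes of anisotropic maximal tori of $\ol H_{x_0}$, are both classified by elliptic Frobenius-twisted classes in $\Omega^{I_F}$. So each stable class contains exactly one rational class with vertex $x_0$. For that class, $W_T=\Omega(H,T)(F)$.
\end{itemize}

Let $P_T(t)$ be the order polynomial of $\ol T$. It is a product of cyclotomic polynomials other than $t-1$, so $P_T(0)=1$. Inertia permutes a basis of simple coroots, so $X_*(T)_{I_F}$ is torsion-free. Tate--Nakayama duality then gives $|\mathrm H^1(F,T)|=P_T(1)$.

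Since $\mathrm H^1(F,H)=1$, the rational classes of embeddings stably conjugate to $T\subset H$ form a torsor under $\mathrm H^1(F,T)$. The group $\Omega(H,T)(F)$ acts on this set. Its orbits are the rational classes of tori $T'$ stably conjugate to $T$, and its stabilizers are the $W_{T'}$. Hence
\begin{equation}\label{eq:mass}
\sum_{T'}\frac1{|W_{T'}|\,P_{T'}(1)}=\frac1{|\Omega(H,T)(F)|}.
\end{equation}

\subsection{Deligne--Lusztig multiplicities}
For a virtual character $\tau$ of $\ol H_x(\F_q)$, put $m_T(\tau)=\sum_\theta\langle\tau,R_{\ol T}(\theta)\rangle$, where $\theta$ runs over all characters of $\ol T(\F_q)$.

\begin{lemma}\label{lem:uT}
The number $m_T(\Theta_x)$ depends only on the stable class of $T$.
\end{lemma}

\begin{proof}
Identify $\ol T(\F_q)$ with the prime-to-$p$ torsion of $T(F)$, and put $f_T=\sum_\theta\langle\Theta_x,R_{\ol T}(\theta)\rangle\theta$. Suppose that $t\in\ol T(\F_q)$ is regular in $H$. Then $x$ is its only fixed point in the building \cite{PY02}. So $\Theta(t)=\Theta_x(t)$, and this equals $f_T(t)$ by \cite[\S7]{DL76}. Thus if $T'$ is stably conjugate to $T$, the function $f_T-f_{T'}$ vanishes at all regular elements.

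By Theorem~\ref{thm:CF}(1), all the $\theta$ occurring in $f_T$ give the same tame inertial parameter in $\ld H$. They therefore lie in one orbit of $\Omega^{I_F}$, and $f_T-f_{T'}$ involves at most $2|\Omega|$ characters. A nonzero combination of $k$ characters of a finite abelian group is nonzero on a proportion at least $1/k$ of the group.

No root is trivial on the maximal unramified subtorus of $T$. So the proportion of non-regular elements is $O(q^{-1})$, with a constant depending only on $n$. We take $c(n)$ so large that this proportion is less than $1/(2|\Omega|)$. Then $f_T=f_{T'}$, and we evaluate at $1$.
\end{proof}

For an irreducible cuspidal character $\tau$ of $\ol H_x(\F_q)$, define a rational function
\[
d_\tau(t)=\varepsilon\sum_{\ol T}\frac{m_T(\tau)}{|W_T|\,P_T(t)}.
\]
The sum is over classes of anisotropic maximal tori of $\ol H_x$, and $\varepsilon$ is $-1$ raised to the $F$-rank of $H$. This rank is the $\F_q$-rank of every $\ol H_x$.

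\begin{lemma}\label{lem:degree}
We have $d_\tau(1)>0$. If $d_\tau(0)\neq0$, then $\tau$ occurs in $R_{\ol T}(\theta)$ for a character $\theta$ which is non-singular in $\ol H_x$.
\end{lemma}

\begin{proof}
A cuspidal character is orthogonal to the Deligne--Lusztig characters of isotropic tori. So $d_\tau$ is the degree polynomial of $\tau$ divided by $|\ol H_x|_{p'}(t)$, the order polynomial of $\ol H_x$ with its power of $t$ removed \cite[\S2.3]{GM20}.

Let $C$ be the connected centralizer, in the dual group, of the semisimple label of $\tau$. By Lusztig's Jordan decomposition \cite[\S2.6]{GM20}, $d_\tau$ is a positive multiple of $D_\upsilon(t)/|C|_{p'}(t)$, where $D_\upsilon$ is the degree polynomial of a unipotent character $\upsilon$ of $C$. By the known unipotent degrees \cite[\S\S13.8--13.9]{Car85}, this is a positive multiple of $t^a$ divided by a product of cyclotomic polynomials. Moreover, $a=0$ only for trivial $\upsilon$.

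By its definition, $d_\tau$ has no pole at $1$. So $t-1$ does not occur in the denominator. The other cyclotomic polynomials are positive at $1$, which proves the first claim. If $d_\tau(0)\ne0$, then $\upsilon$ is trivial, so $t-1$ does not divide $|C|_{p'}(t)$. Then $C$ has $\F_q$-rank $0$ and is a torus. This is the second claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
Write $\Theta_x=\sum_\tau c_{x,\tau}\tau$, and let $x$ run over the orbits of vertices. By Lemma~\ref{lem:uT} and \eqref{eq:mass},
\[
\sum_{x,\tau}c_{x,\tau}d_\tau(1)
=\varepsilon\sum_{T}\frac{m_T(\Theta_x)}{|W_T|\,P_T(1)}
=\varepsilon\sum_{\ol T\subset\ol H_{x_0}}\frac{m_T(\Theta_{x_0})}{|W_T|}
=\sum_\tau c_{x_0,\tau}d_\tau(0).
\]
The left side is positive by Lemma~\ref{lem:degree}. Hence some constituent $\tau$ of $\Theta_{x_0}$ has $d_\tau(0)\neq0$, and it comes from a character $\theta$ which is non-singular in $\ol H_{x_0}$.

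This says that $\theta\circ\Nm\circ\alpha^\vee\neq1$ for every non-divisible relative root $\alpha$ over $F^{\mathrm{unr}}$. If $2\alpha$ is also a root, the same holds for it, because $\alpha^\vee=2(2\alpha)^\vee$. So the constituent of $\Theta$ induced from $\tau$ is non-singular in the sense of \cite[\S7.2]{CF26a}.
\end{proof}

\section{Computation of L-parameters}\label{sec:main}

\subsection{L-embeddings}\label{ss:embeddings}
The characters $\chi''_\beta$ define L-embeddings $\ld G^i\to\ld G^{i+1}$ \cite[\S6]{Kal21a}, \cite[\S4.3]{CF26a}. We let $\ld j_{G^0,G}$ be their composite. It is unchanged by the twists of \S\ref{ss:towers}. For a Levi subgroup $M\subset G$, let $\ld j_{M,G}$ be the standard embedding.

Let $T$ be a maximally unramified maximal torus of $G^0$. Complete $\chi''$ by the canonical $\chi$-data on the roots of $G^0$. This defines $\ld j_{T,G^0}$ and $\ld j_{T,G}$. By \cite[Proposition 6.9]{Kal21a}, embeddings compose when $\chi$-data are inflated by norms, so
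\begin{equation}\label{eq:compose}
\ld j_{T,G}\sim\ld j_{G^0,G}\circ\ld j_{T,G^0}.
\end{equation}
Suppose that $\Psi$ is non-singular, with pair $(T,\theta)$. Theorem~\ref{thm:CF}(2) for $G^0$ gives $\rho^{\FS}(\pi_0\otimes\phi)\sim\ld j_{T,G^0}\circ\ld\theta$. So \eqref{eq:def} is Kaletha's parameter $\ld j_{T,G}\circ\ld\theta$ in this case.

\begin{lemma}\label{lem:embeddings}
In the setting of \S\ref{ss:jacquet}, let $T$ be a maximally unramified maximal torus of $M^0$. For every character $\theta$ of $T(F)$,
\[
\ld j_{T,G}\circ\ld\theta\sim\ld j_{M,G}\circ\ld j_{T,M}\circ\ld(\theta\eta).
\]
\end{lemma}

\begin{proof}
By \cite[Proposition 6.9]{Kal21a} and \cite[Lemma 4.5.2]{CF26a}, the embedding $\ld j_{M,G}\circ\ld j_{T,M}$ comes from the $\chi$-data which equal $\chi''_M$ on the roots of $M$ and are trivial elsewhere. The ratio of $\chi''$ to these data is trivial on the roots of $G^0$, and it is $(\zeta_\alpha)$ on the remaining roots. By \cite[Lemma 4.4.2]{CF26a}, the two embeddings differ by the cocycle dual to $\prod\zeta_\alpha^1\circ\alpha$. This character is $\eta|_{T(F)}$ by \eqref{eq:etaT}.
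\end{proof}

\subsection{The main theorem}\label{ss:mainthm}

\begin{defn}\label{def:stable}
A \emph{stable parametrization} for $G$ assigns a semisimple L-parameter $\rho(\pi)$ to each irreducible representation $\pi$ of each Levi subgroup of each inner twist of $G$, subject to two conditions.
\begin{enumerate}
\item $\rho$ is compatible with normalized parabolic induction.
\item Let $\lambda$ be a parameter and let $G_1,G_2$ be inner twists of $G$. The set $\Pi_j$ of essentially square-integrable representations $\pi$ of $G_j(F)$ with $\rho(\pi)\sim\lambda$ is finite. There are $c_\pi>0$ and $e_j\in\CC^\times$ such that $(e_j\sum_{\pi\in\Pi_j}c_\pi\Theta_\pi)_{j=1,2}$ is stable on the elliptic set.
\end{enumerate}
\end{defn}

The next lemma is a consequence of Hansen's theorem.

\begin{lemma}\label{lem:FSstable}
$\rho^{\FS}$ is a stable parametrization.
\end{lemma}

\begin{proof}
Only the last assertion of (2) needs proof. The members of $\Pi_1\cup\Pi_2$ have a common central character $\xi$ on $A_G(F)$. Fix Haar measures. For a cuspidal function $f$ on $G_j(F)$, the Plancherel formula, after an unramified twist, reads
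\[
\int_{A_G(F)}f(a)\xi(a)\,da=\sum_\pi d(\pi)\Theta_\pi(f).
\]
The sum is finite. It runs over the essentially square-integrable $\pi$ on which $A_G(F)$ acts by $\xi$, and $d(\pi)>0$ is the formal degree.

By \cite[\S3]{Kot88}, there are $e_j\neq0$ such that $e_1f_1(a)+e_2f_2(a)=0$ for all central $a$ and all unstable $(f_1,f_2)$. Apply this to $(z*f_1,z*f_2)$, for $(f_1,f_2)$ unstable and cuspidal, where $z$ separates $\lambda$ from the other parameters in the two sums. This proves (2) with $c_\pi=d(\pi)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\rho$ be a stable parametrization for $G$, where $G_{\der}$ is simply connected. Let $\Psi$ be a normalized irreducible Yu datum for $G$. There are a Levi subgroup $M$ of an inner twist of $G$ and a non-singular normalized Yu datum $\Psi_M$ for $M$ such that
\[
\rho(\pi(\Psi))\sim\ld j_{M,G}\circ\rho(\pi(\Psi_M))
\qquad\text{and}\qquad
\rho^{\Kal}(\Psi)\sim\ld j_{M,G}\circ\rho^{\Kal}(\Psi_M).
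\]
If $G^0$ is an unramified twisted Levi of $G$, then the torus of $\Psi_M$ is maximally unramified in $M$.
\end{thm}

\begin{proof}
Let $\Psi$ consist of a tower together with $(x,\tau)$, so that $\pi_0=\cInd\tau$. Put $\lambda=\rho(\pi(\Psi))$ and $\lambda_0=\rho^{\FS}(\pi_0)$. Choose $z$ such that $G^0_z$ is quasi-split.

\emph{Step 1: passing to the quasi-split form.} Let $\Theta$ and $\Theta'$ be the positive characters of $G(F)$ and $G_z(F)$ attached to $\lambda$ by Definition~\ref{def:stable}(2). Up to nonzero scalars, they form a stable family by (S2). By Proposition~\ref{prop:transfer} and Lemma~\ref{lem:parts}, there is $c\neq0$ such that
\[
\bigl((R\Theta)[\lambda_0],\ c\,(R\Theta')[\lambda_0]\bigr)
\]
is stable on the elliptic set.

By Lemma~\ref{lem:yu} we have $\tau\subset V_x(\pi(\Psi))$, so $\pi_0$ occurs in the positive character $(R\Theta)[\lambda_0]$. This character then pairs nontrivially with a matrix coefficient of $\pi_0$, which is cuspidal. So it is nonzero on the elliptic set. Elliptic elements transfer to $G_z^0$, and therefore $(R\Theta')[\lambda_0]\neq0$.

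\emph{Step 2: passing to a Levi.} Choose a parabolic $P^0=M^0U^0$ of $G_z^0$ which is minimal subject to $r_{P^0}((R\Theta')[\lambda_0])\neq0$. There is no cancellation in a positive character, so every constituent of this Jacquet module is supercuspidal. Let $\lambda_1$ be the Fargues--Scholze parameter of one of them. Then $\ld j_{M^0,G^0}\circ\lambda_1\sim\lambda_0$, and
\[
\Xi=(r_{P^0}R\Theta')[\lambda_1]=\bigl(r_{P^0}((R\Theta')[\lambda_0])\bigr)[\lambda_1]
\]
is a nonzero positive combination of depth $0$ supercuspidal characters.

Let $P=MU\subset G_z$ and $\eta$ be as in \S\ref{ss:jacquet}. The character $r_P\Theta'$ is stable by (S3). So $R_M(r_P\Theta')$ is stable on the elliptic set, by Proposition~\ref{prop:transfer} for $M$. It agrees there with $\eta\otimes r_{P^0}R\Theta'$, by Proposition~\ref{prop:jacquet} and Lemma~\ref{lem:basic}(1). As $\eta$ is stable, Lemma~\ref{lem:parts} shows that $\Xi$ is stable on the elliptic set.

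The group $M^0$ is quasi-split. By Proposition~\ref{prop:generic}, $\Xi$ has a non-singular constituent $\sigma_0=\cInd_{M^0(F)_{[y]}}^{M^0(F)}\tau'$. Let $(T,\theta_0)$ be its torus-character pair.

\emph{Step 3: the datum $\Psi_M$.} Let $\Psi_M$ consist of the tower of $M$ together with $(y,\tau'\otimes\eta)$. Its torus-character pair is $(T,\theta_0\eta\phi)$. The group $M^0_{\der}(F)$ is perfect, so $\eta$ is trivial on it. Hence $\Psi_M$ is non-singular.

The representation $\sigma_0$ is a subquotient of $r_{P^0}R\pi'$ for some constituent $\pi'$ of $\Theta'$. By Proposition~\ref{prop:jacquet}, $\tau'\otimes\eta$ occurs in $V_y^M(\sigma)$ for an irreducible subquotient $\sigma$ of $r_P\pi'$. Since $\sigma$ has a central character, $V_y^M(\sigma)$ is semisimple. Lemma~\ref{lem:yu} and Frobenius reciprocity now give $\sigma\cong\pi(\Psi_M)$. Therefore
\[
\rho(\pi(\Psi))\sim\rho(\pi')\sim\ld j_{M,G}\circ\rho(\pi(\Psi_M)).
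\]

\emph{Step 4: the explicit parameter.} Theorem~\ref{thm:CF}(2) for $M^0$ gives $\lambda_1\sim\ld j_{T,M^0}\circ\ld\theta_0$. The torus $T$ is also maximally unramified in $G^0_z$, and $\lambda_0\sim\ld j_{T,G^0}\circ\ld\theta_0$. Twist by $\phi$, and apply \eqref{eq:compose} and Lemma~\ref{lem:embeddings}. This gives
\[
\rho^{\Kal}(\Psi)\sim\ld j_{T,G}\circ\ld(\theta_0\phi)\sim\ld j_{M,G}\circ\ld j_{T,M}\circ\ld(\theta_0\eta\phi)\sim\ld j_{M,G}\circ\rho^{\Kal}(\Psi_M).
\]

Finally, suppose that $G^0$ is an unramified twisted Levi. Then $G^0_z$ is the centralizer in $G_z$ of an unramified subtorus of its center. The centralizer in $G_z$ of the maximal unramified subtorus of $T$ thus lies in $G^0_z$, and so equals $T$. This is the last assertion.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}
The formula in Theorem~\ref{thm:B} is immediate from Theorem~\ref{thm:main}. For uniqueness we also need this formula on each Levi subgroup $L$ of an inner twist of $G$. The proof of Theorem~\ref{thm:main} gives it once Definition~\ref{def:stable}(2) is imposed on $L$ as well; this is how the requirement on discrete packets in Theorem~\ref{thm:B} is meant, and $\rho^{\FS}$ meets it by Lemma~\ref{lem:FSstable}. Then $\rho$ is determined on all supercuspidals of Levi subgroups, and hence everywhere.

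For Theorem~\ref{thm:A}, suppose first that $G_{\der}$ is simply connected. Apply Theorem~\ref{thm:main} to $\rho^{\FS}$, and then apply Theorem~\ref{thm:CF}(2) to $\Psi_M$.

In general, choose a $z$-extension $\wt G\to G$ of bounded rank with tame kernel $Z$, and pull $\Psi$ back to $\wt G$. Both sides of the comparison are compatible with this pullback. It remains to see that two parameters for $G$ over $E=F$ or $E=F_N$ which are conjugate under the dual group of $\wt G$ are $\wh G$-conjugate. A conjugating element maps to $\wh Z^{W_E}$. This group is connected, because $Z$ is induced, so the $W_E$-fixed part of the center of the dual group of $\wt G$ surjects onto it. We can therefore move the conjugating element into $\wh G$. \qed

\appendix
\section{Some calculations with Weil representations}\label{app}

\subsection{The character of $\omega_{V,\chi}$}
We keep the notation $E/E_0$, $\kappa$, $V$, $\chi$ of \S\ref{ss:weil}, and write $\Theta_V$ for the character of $\omega_{V,\chi}$. Let $g\in\mathrm U(V)$ with $\det(g-1)\neq0$.

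Let $\Lambda^+\subset\Lambda$ be mutually dual $g$-stable $\cO_F$-lattices. Then $S=\bigoplus_{v\in V/\Lambda}h(v)S^{\Lambda^+}$, and $\Theta_V(g)$ is the sum of the traces of $g$ on the summands with $(g-1)v\in\Lambda$. We use two cases. First,
\begin{equation}\label{eq:A1}
\Theta_V(g)=\tr(g\mid S^{\Lambda^+})\qquad\text{if }(g-1)\Lambda=\Lambda.
\end{equation}
Second, suppose that $\Lambda=\Lambda^+$ and that $g$ is topologically unipotent. Let $g$ act on the line $S^\Lambda$ by $\xi(g)$. For $v\in(g-1)^{-1}\Lambda$, it acts on $h(v)S^\Lambda$ by $\xi(g)\psi(Q_g(v))$, where $Q_g(v)=\frac12\langle gv,v\rangle$. Summing over $v$ gives
\begin{equation}\label{eq:A2}
\Theta_V(g)=\xi(g)\,\gamma(Q_g)\,|\det(g-1)|_E^{-1/2},
\end{equation}
where $\gamma(Q_g)$ is the Weil index of $\psi\circ Q_g$.

Let $\gamma_E$ be the Weil index of $\psi\circ\Tr_{E_0/F}\circ\Nm_{E/E_0}$. The next formula is a variant of Howe's \cite{How73}.

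\begin{lemma}\label{lem:howe}
We have
\[
\Theta_V(g)=c(V)\,\chi(\det(g-1))\,|\det(g-1)|_E^{-1/2}.
\]
The constant $c(V)$ is multiplicative in orthogonal sums. For a line with form $bv\ol{v'}$ it equals $\chi(b)\gamma_E$.
\end{lemma}

\begin{proof}
Let $D\subset V\oplus(-V)$ be the diagonal, and let $P_D$ be its stabilizer. The Heisenberg representation of $V\oplus(-V)$ is $S\otimes S^\vee$. The trace is a $D$-invariant functional on it, and the identity is a $D$-invariant generalized vector. By (K1), $\Theta_V(g)$ is their matrix coefficient at $(g,1)$.

For $k\in\mathrm U(V\oplus(-V))$, let $\partial(k)$ be the determinant of the map $D\to(V\oplus(-V))/D$ induced by $k$. The set $\{\partial\neq0\}$ is a single $P_D$-double coset. By (K2), the matrix coefficient transforms under $P_D\times P_D$ in the same way as $\chi(\partial)|\partial|_E^{-1/2}$, so the two are proportional there. Since $\partial(g,1)=\det(g-1)$, the formula follows. Multiplicativity follows from (K1).

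For a line, take $g$ close to $1$ and put $y=(g-\ol g)/2$. Then $\xi(g)=1$ and $\chi(g-1)=\chi(y)$. Also $Q_g(v)=\Tr_{E_0/F}(by\,v\ol v)$, whose Weil index is $\kappa(by)\gamma_E=\chi(b)\chi(y)\gamma_E$. Now compare with \eqref{eq:A2}.
\end{proof}

\begin{lemma}\label{lem:prop}
If $\chi^4=1$, then a topologically unipotent $g\in\mathrm U(V)$ which preserves a self-dual lattice $\Lambda$ acts trivially on $S^\Lambda$.
\end{lemma}

\begin{proof}
By density we may assume that $\det(g-1)\neq0$. Then $\xi(g)^8=1$ by \eqref{eq:A2} and Lemma~\ref{lem:howe}. But the order of $\xi(g)$ is a power of $p$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:trace}}\label{app:trace}
We treat each $\frn_\beta=\frn_\beta^s\oplus\frn_\beta'$ separately. By (K1), the trace is a product of contributions from the two summands. Note that $g-1$ is an automorphism of $L_x\cap\frn'_\beta$ and of $L_x^+\cap\frn'_\beta$.

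Suppose that $\beta$ is asymmetric, with $\frn_\beta=D\oplus D^*$. Take $\Lambda_\beta=(L_x\cap D^s)\oplus(L_x^+\cap(D^*)^s)$. The trace is then the number of fixed points of $g$ on the finite space $(L_x\cap D^*\cap\frn')/(L_x^+\cap D^*\cap\frn')$, which is $1$. Also $\gamma(\frn_\beta')=1$, since $B$ is hyperbolic on $\frn_\beta'$.

Suppose that $\beta$ is symmetric. The element $\log u$ acts nilpotently on $(L_x\cap\frn_\beta^s)/(L_x^+\cap\frn_\beta^s)$, so it preserves a Lagrangian. Let $\Lambda_\beta$ be the preimage of this Lagrangian. The first summand contributes $1$ by Lemma~\ref{lem:prop}. By \eqref{eq:A1}, Lemma~\ref{lem:howe} and the tameness of $\chi''_\beta$, the second contributes
\[
c(\frn_\beta')\,\chi''_\beta(\det(s-1\mid\frn_\beta')).
\]
Let $\frn_\beta\subset\frn^i$, and let $a_\beta\in F_\beta$ be the scalar by which $\ad X_i$ acts on $\frn_\beta$. Then $B(v,v')=\langle a_\beta^{-1}v,v'\rangle$. A line with form $bv\ol{v'}$ thus has $\gamma=\kappa(b/a_\beta)\gamma_E$, which is $\chi''_\beta(a_\beta)^{-1}$ times its constant $c$. Diagonalizing $\frn'_\beta$, we obtain the lemma with
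\[
\Delta(s)=\prod_{\beta\text{ symmetric}}\chi''_\beta\bigl(\det(a_\beta(s-1)\mid\frn_\beta')\bigr).
\]
Each determinant depends only on the eigenvalues of $s$ on the weight space of $\beta$, and so only on the geometric conjugacy class of $s$. \qed

\subsection{Proof of Proposition~\ref{prop:fks}}\label{app:fks}
The action on $S_x$ is $\xi\otimes\omega_x^{\mathrm{fin}}$ for some character $\xi$ of $G^0(F)_{[x]}$, and we must show that $\xi=\epsilon$.

In a finite Weil representation, a unipotent element which preserves a Lagrangian acts trivially on the line fixed by that Lagrangian. So Lemma~\ref{lem:trace} with $s=1$ shows that $\xi$ is trivial on topologically unipotent elements. The same is true of $\epsilon$.

An element $s$ as in \S\ref{ss:hyp}(e) lies in a maximal torus $T\subset G^0$ with $x\in\cB(T)$, because $x$ lies in the building of its centralizer \cite{PY02}. So it suffices to compare $\xi$ and $\epsilon$ on $T(F)_{[x]}$. By \eqref{eq:rootwise}, we have $\xi=\prod_\alpha\xi_\alpha\circ\alpha$ there, and $\epsilon$ has a similar factorization, given in \cite[\S A.3]{CF26a}.

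Fix a root $\alpha$ on $\frn^i$ lying over $\beta$. Let $m=e(\alpha/\beta)$ if $\beta$ is symmetric ramified, and $m=0$ otherwise. Then $\chi''_\alpha$ restricts to $\sgn_{\F_\alpha^\times}^m$ on units. Let $o=1$ if $r_i/2\in\mathrm{ord}_x(\alpha)$, and $o=0$ otherwise. Thus $o=1$ exactly when $\frn_\alpha$ contributes to $L_x/L_x^+$.

\subsubsection{Asymmetric roots}
Here $\omega_\alpha$ acts by $\chi''_\alpha$ times a permutation representation. The finite Weil representation is $\sgn_{\F_\alpha^\times}^o$ times the same permutation representation. So $\xi_\alpha=\sgn_{\F_\alpha^\times}^{m+o}$, which is the factor of $\epsilon$.

\subsubsection{Symmetric unramified roots}
Let $\chi_0$ be the unramified quadratic character of $F_\alpha^\times$. By (K3), $\omega_\alpha=\omega_{\frn_\alpha,\chi_0}\otimes\sgn_{\F_\alpha^1}^m$. Let $g$ have norm $1$ and nontrivial reduction. By \eqref{eq:A1} and Lemma~\ref{lem:howe}, the trace of $\omega_{\frn_\alpha,\chi_0}(g)$ on the $(L_x^+\cap\frn_\alpha)$-fixed vectors does not depend on $g$.

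The trace of $g$ in the finite Weil representation is $(-\sgn_{\F_\alpha^1}(g))^o$ \cite[Corollary 4.8.1]{Ger77}. So the character $\xi_\alpha\sgn_{\F_\alpha^1}^{m+o}$ is constant outside a subgroup of index greater than $2$, and it must be trivial. Hence $\xi_\alpha=\sgn_{\F_\alpha^1}^{m+o}$, which is again the factor of $\epsilon$.

\subsubsection{Symmetric ramified roots}
Now $o=0$, since a line over $\F_\alpha=\F_{\pm\alpha}$ has no symplectic form. It remains to compute $\xi_\alpha(-1)$. In the notation of \cite[\S\S3.2, 4.2]{CF26a}, the form on $\frn_\alpha$ is $bv\ol{v'}$ with $b=a_\alpha c_\alpha$, and $\chi''_\alpha(c_\alpha)=f_{(G,T)}(\alpha)$.

Write $\sgn=\sgn_{\F_\alpha^\times}$, and let $\mathfrak G=\mathfrak G_{\F_\alpha}(\psi^0)$ be the normalized Gauss sum. The norm form of $F_\alpha/F_{\pm\alpha}$ is $v_1^2-\varpi'v_2^2$ for a uniformizer $\varpi'$. Only the first term contributes to its Weil index, so $\gamma_E=\sgn(e_\alpha/2)\mathfrak G$. By \eqref{eq:A1} and Lemma~\ref{lem:howe},
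\[
\xi_\alpha(-1)=\chi''_\alpha(-2b)\gamma_E=f_{(G,T)}(\alpha)\,\chi''_\alpha(a_\alpha)\sgn(-e_\alpha)\,\mathfrak G.
\]
By \cite[\S A.2]{CF26a}, which follows \cite[Lemma 4.2.7]{FKS23}, we have\footnote{The squared length $\ell_{p'}(\alpha^\vee)$ is normalized in the same way in $\chi''$ and in $\epsilon$.}
\[
\chi''_\alpha(\ell_{p'}(\alpha^\vee)a_\alpha)=(-1)^{[\F_\alpha:\F_q]+1}\sgn(-1)^{(m-1)/2}\,\mathfrak G.
\]
Since $\mathfrak G^2=\sgn(-1)$, it follows that
\[
\xi_\alpha(-1)=f_{(G,T)}(\alpha)\,(-1)^{[\F_\alpha:\F_q]+1}\sgn\bigl(e_\alpha\ell_{p'}(\alpha^\vee)(-1)^{(m-1)/2}\bigr).
\]
This is the factor of $\epsilon$ at $\alpha$. \qed

\end{document}
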